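# Sharp dependence on ellipticity in the Krylov–Safonov theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $n\ge3$, we prove that the optimal Hölder exponent in the Krylov–Safonov theorem is $\exp(-\Theta(\Lambda^{n-1}))$ as the ellipticity ratio $\Lambda$ tends to infinity. We also show that the optimal weak Harnack exponent has order $\Lambda^{1-n}$. Finally, we determine the optimal $W^{2,\varepsilon}$ exponent for supersolutions exactly, for all $n\ge2$ and $\Lambda>1$. In particular, this proves a conjecture of Mooney.

## 1. Introduction

Let $M^\pm_\Lambda$ be the Pucci operators for the matrices $I\le A\le\Lambda I$. We consider continuous viscosity solutions of
$$M^-_\Lambda(D^2u)\le0\le M^+_\Lambda(D^2u).\tag{1.1}$$
A *supersolution* satisfies the first inequality. The estimates of Krylov–Safonov [KS] and Lin [Li] (see [CC]) give rise to four quantities depending on $n$ and $\Lambda$.

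* $\alpha(n,\Lambda)$ is the supremum of the $\alpha\le1$ such that every solution in $B_1$ lies in $C^\alpha(B_{1/2})$.
* $H(n,\Lambda)$ is the least $H$ such that $\sup_{B_{1/2}}u\le H\inf_{B_{1/2}}u$ for all positive solutions in $B_1$.
* $\varepsilon_{\rm wH}(n,\Lambda)$ is the supremum of the $q$ such that $|\{u>t\}\cap B_{1/2}|\le C(n,\Lambda,q)(u(0)/t)^q$ for all nonnegative supersolutions in $B_4$ and all $t>0$.
* $\varepsilon_{\rm Hess}(n,\Lambda)$ is the supremum of the $q$ such that $\int_{B_{1/2}}\underline\Theta_u^{\,q}\le C(n,\Lambda,q)\|u\|_\infty^q$ for all supersolutions $u\in C(\overline B_1)$. Here $\underline\Theta_u(x)$ is the least $a\ge0$ such that a paraboloid with Hessian $-aI$ lies below $u$ in $B_1$ and touches it at $x$.

### Previous results

Improving on Le [Le], Mooney [M, Theorems 2.1 and 2.5] proved that $\varepsilon_{\rm Hess}$ and $\varepsilon_{\rm wH}$ are at least $\varepsilon_M:=2^{-3}(2n\Lambda)^{1-n}$. Precisely, positive supersolutions in $B_4$ satisfy
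$$|\{u\ge2^{64n^2\Lambda}u(0)t\}\cap B_{1/2}|\le|B_{1/2}|\,t^{-\varepsilon_M}\qquad(t\ge2).\tag{1.2}$$
As he observed, this gives $\alpha(n,\Lambda)\ge\exp(-C\Lambda^{n-1})$. He conjectured that $\Lambda^{1-n}$ is the true order of $\varepsilon_{\rm Hess}$ [M, Remark 2.2].

In the other direction, Safonov [S] showed that $\alpha(3,\Lambda)\to0$. The fundamental solution gives $\varepsilon_{\rm wH}=O(\Lambda^{-1})$. Examples of Armstrong–Silvestre–Smart [ASS] and Nascimento–Teixeira [NT1] give $\varepsilon_{\rm Hess}\le n/((n-1)\Lambda+1)$. We know of no earlier upper bound for any of these three exponents in which the power of $\Lambda$ depends on $n$.

For $\Lambda>1$ and $1\le r\le n-1$, let $p_r\in(0,1)$ be the unique solution of
$$\int_0^1z^{-p}\,\frac{d}{dz}\Big[(1-z)^r\Big(1+\frac{\Lambda r}{n-r}z\Big)^{n-r}\Big]dz=0.\tag{1.3}$$
Nascimento and Teixeira [NT2, Theorem 1.3] recently proved that $\varepsilon_{\rm Hess}\ge\min_rp_r$. This matches the known examples when $n=2$, and when $n=3$ and $\Lambda\le4$. For $n\ge3$ and large $\Lambda$, it leaves the gap between $\Lambda^{1-n}$ and $\Lambda^{-1}$.

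For equations in divergence form and $n\ge3$, the optimal Hölder exponent is $\exp(-\Theta(\sqrt\Lambda))$, by Bombieri–Giusti [BG] and Guerra [G]. There the power of $\Lambda$ does not depend on the dimension.

### New results

Throughout, $c,C>0$ depend only on $n$.

**Theorem 1.** *Let $n\ge3$ and $\Lambda\ge\Lambda_0(n)$. Then*
$$\exp(-C\Lambda^{n-1})\le\alpha(n,\Lambda)\le\exp(-c\Lambda^{n-1}),$$
$$c\Lambda^{n-1}\le\log H(n,\Lambda)\le C\Lambda^{n-1}\log\Lambda .$$
*More precisely, there are $0<\alpha\le\exp(-c\Lambda^{n-1})$ and a solution $u$ of (1.1) in $B_1$ with $\operatorname{osc}_{B_r}u\ge r^\alpha$ for all $0<r\le1$. This $u$ is a uniform limit of smooth solutions of equations $\sum_ia_i(x)v_{ii}=0$ with smooth coefficients $1\le a_i\le\Lambda$.*

**Theorem 2.** *For $n\ge2$ and $\Lambda\ge\Lambda_0(n)$, we have $c\Lambda^{1-n}\le\varepsilon_{\rm wH}(n,\Lambda)\le C\Lambda^{1-n}$.*

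**Theorem 3.** *For all $n\ge2$ and $\Lambda>1$,*
$$\varepsilon_{\rm Hess}(n,\Lambda)=\min_{1\le r\le n-1}p_r .$$
*In particular, $\varepsilon_{\rm Hess}(n,\Lambda)\sim n(n-1)^n\Lambda^{1-n}$ as $\Lambda\to\infty$, so Mooney's conjecture holds.*

The new assertions are the upper bounds for the three exponents and the lower bound for $H$. The lower bounds for the exponents are those quoted above. The upper bound for $H$ is a routine consequence of (1.2), and we do not know whether its logarithm is needed.

### The idea of Theorem 1

We construct two supersolutions $U^\nu=-\log|x|+V^\nu$, $\nu=1,2$, with $V^\nu\ge0$. Each $V^\nu$ is much smaller than $1/\alpha$ somewhere on every small sphere about the origin, while $V^1+V^2>2/\alpha$ everywhere near the origin. A solution is then trapped between $|x|^\alpha(1-\alpha V^2)$ and $|x|^\alpha(\alpha V^1-1)$.

The $U^\nu$ are built in rounds, at finer and finer scales. We maintain the invariant that, at each point, one of them needs only a bounded ellipticity ratio. A round multiplies the concavity of that function by a large factor $e^g$, outside a set of density $\eta\approx g\Lambda^{1-n}$ (Section 4). On the exceptional set we use two disjoint networks of tubes, which exist because $n\ge3$ (Sections 3 and 6). Making room for the networks consumes only a fraction $O(\eta)$ of the available ellipticity (Section 5). We can therefore afford about $1/\eta$ rounds, for a total gain of $e^{cg/\eta}=\exp(c\Lambda^{n-1})$.

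The use of thin tubes was suggested in [M, Remark 2.2]. We also use periodic correctors as in homogenization [BLP]. The proof of Theorem 3 in Section 8 is independent of the rest and uses staircase laminates, in the spirit of [CFM, AFS].

## 2. Notation

We write $Z_h$ for the open $h$-neighbourhood of a set $Z$, and $[F]_r$ for the convolution of $F$ with a standard mollifier supported in $B_r$. For real $t$, put $\|t\|=\operatorname{dist}(t,\mathbb Z)$. "Periodic" means $1$-periodic in each variable. Vectors are ordered coordinatewise, and $\mathbf 1=(1,\dots,1)$.

For $M\in\mathbb R^n$ put
$$w(M)=-\min_iM_i,\qquad\rho(M)=\frac{\sum_iM_i}{w(M)}\quad\text{when }w(M)>0 .$$
Then
$$0\le M_i+w\le\sum_k(M_k+w)=(\rho+n)w.\tag{2.1}$$
If $M\le M'$ and $w(M')>0$, then $w(M)\ge w(M')$ and $\rho(M)\le\max(\rho(M'),0)$. If $M_j=-w$, then
$$(\mathbf 1+(\Lambda-1)e_j)\cdot M=(\rho+1-\Lambda)w.\tag{2.2}$$

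For smooth $U$, let $\mathbf DU=(U_{11},\dots,U_{nn})$, $w=w(\mathbf DU)$ and $\rho=\rho(\mathbf DU)$. Decorations carry over, so that $\tilde w,\tilde\rho$ belong to $\tilde U$. By (2.2), $U$ is a supersolution where $w>0$ and $\rho\le\Lambda-1$.

We call $U$ **$h$-tame** on a set if $w>0$ and $|\nabla U_{ii}|\le w/h$ there, for all $i$. Then $|\nabla\log w|\le1/h$ and $|\nabla\log(\rho+3n)|\le1/h$. Hence, along a segment of length $|x-x'|\le sh$ in that set, with $s\le1$,
$$|U_{ii}(x')-U_{ii}(x)|,\ |w(x')-w(x)|\le2s\,w(x),\qquad\rho(x')+3n\le e^s(\rho(x)+3n).\tag{2.3}$$

An **$(h,P)$-correction** of $U$ in an open set $\Omega$, where $P\ge1$, is a function $0\le\varphi\in C_c^\infty(\Omega)$ such that $\tilde U=U+\varphi$ satisfies
$$w+\sum_{k=0}^3h^{k-2}|D^k\varphi|\le P\tilde w\quad\text{in }\Omega.\tag{2.4}$$
If $U$ is $h$-tame, then $\tilde U$ is $(h/P)$-tame. An $(h,P)$-correction followed by an $(h',P')$-correction, with $h'\le h$, is an $(h,PP'h/h')$-correction.

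## 3. Networks

Let $\delta_0=\delta_0(n)\le1/100$ be small. Take parameters
$$0<\delta\le\delta_0,\qquad\theta_1,\dots,\theta_n\in[\delta,1/10],\qquad K\ge1.$$
The associated *network* is
$$\mathcal N=\{y:\ \|y_i\|\le\theta_i/2+2\delta\text{ for at least }n-1\text{ indices }i\}.$$
For $\theta\in[\delta,1/10]$, let $f_\theta$ be the periodic function with minimum $0$ and
$$f_\theta''=[\theta^{-1}1_{\{\|t\|\le\theta/2\}}]_{\delta/2}-1.$$
Then $f_\theta\le1$, $|f_\theta'|\le1$, $-1\le f''_\theta\le\theta^{-1}-1$ and $|f_\theta'''|\le C\delta^{-2}$. Moreover, $f_\theta''=-1$ where $\|t\|\ge(\theta+\delta)/2$.

**Lemma 3.1.** *Let $c_1=1/(2n+2)$. There is a smooth periodic function $B$ with $0<B\le Ce^K$ and $|D^kB|\le C(K/\delta)^kB$ for $k\le3$, such that:*

(i) *At each $y$, either $B\le Ce^{-2K}$, or there is an $i$ with $f_{\theta_i}''(y_i)=-1$ and $B_{ii}\le-c_1B$.*

(ii) *Outside $\mathcal N$, we have $B\ge e^K$ and $-CB\le B_{ii}\le CB/\delta$. If in addition $\|y_i\|\ge\delta$, then $B_{ii}\le-c_1B$.*

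*Proof.* Fix a smooth nondecreasing $\gamma$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $\gamma''\le0$ where $\gamma\ge1/(4n)$. Fix a smooth, concave, nondecreasing $\Phi$ with $\Phi(s)=s$ for $s\le1/2$ and $\Phi(s)=1$ for $s\ge2$. Define
$$d_i=8K\gamma\Big(\frac{\|y_i\|-\theta_i/2-\delta}{\delta}\Big),\qquad\phi=\sum_id_i-\frac1n\log\sum_ie^{nd_i},$$
$$G=\Phi(e^{\phi-8K+2}),\qquad F=1+\sum_if_\delta(y_i),\qquad B=e^K\sqrt{FG}.$$
The derivatives of positive order of $\phi$ with respect to $d$, and of $s\mapsto\log\Phi(e^s)$, are bounded. This gives the bounds on $D^kB$. We also have
$$\sum_id_i-\max_id_i-1\le\phi\le\sum_id_i-\max_id_i$$
and
$$\frac{B_{ii}}B=\frac12\Big(\frac{F_{ii}}F+\frac{G_{ii}}G\Big)-\frac14\Big(\frac{F_i}F-\frac{G_i}G\Big)^2.\tag{3.1}$$

If $\max d_i\le2K/n$, then $\phi\le2K$, so $B\le Ce^{-2K}$. Otherwise, let $d_i$ be the largest entry. Then $d_i''\le0$ and $\|y_i\|>\theta_i/2+\delta$, so $f''_{\theta_i}(y_i)=F_{ii}=-1$. With $t=e^{nd_i}/\sum_ke^{nd_k}\ge1/n$, we find
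$$\partial_{d_i}e^\phi=(1-t)e^\phi\ge0,\qquad\partial_{d_i}^2e^\phi=(1-t)(1-t-nt)e^\phi\le0.$$
Hence $G_{ii}\le0$, and (3.1) gives (i).

Outside $\mathcal N$, two of the $d_i$ equal $8K$. Thus $\phi\ge8K-1$ and $B=e^K\sqrt F$, which gives (ii). ∎

**Lemma 3.2.** *Let $Z$ be compact. Let $U$ be $h$-tame on $Z_h$ with $\rho\le\lambda$ there, where $1\le\lambda\le\delta^3e^K$. Put $P=\lambda K/\delta$ and $\mu=hP^{-C_1}$, with $C_1=C_1(n)$ large. Fix $y_0\in\mathbb R^n$ and write $y=x/\mu-y_0$. There is an $(h,P^C)$-correction of $U$ in $Z_h$ with the following properties on $Z_h$.*

(a) *We have $\tilde w\ge w/2$ and*
$$\frac{\tilde U_{ii}}{\tilde w}\le\frac{1+C\delta}{\theta_i}\Big(1+\frac{U_{ii}}w\Big)+C\frac{K^2}{\delta^2}.$$

(b) *If $y\notin\mathcal N$, then $\tilde\rho\le C(\rho+n+1)/\delta$.*

(c) *If $y\notin\mathcal N$ and $x\in Z$, then $ce^Kw\le\tilde w\le Ce^Kw$ and $\tilde\rho\le C/\delta$. If also $\|y_i\|\ge\delta$ for all $i$, then $\mathbf D\tilde U\le-ce^Kw\mathbf 1$.*

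*Proof.* Choose cutoffs $\zeta_0,\zeta_1\in C_c^\infty(Z_{h/2};[0,1])$ with $|D^k\zeta_j|\le Ch^{-k}$, such that $\zeta_0=1$ on $Z$ and $\zeta_1=1$ on $\operatorname{supp}\zeta_0$. With $m=\lceil K\rceil+3$, set
$$b_i=\zeta_1\big[(U_{ii}+(1-4\delta)w)_+\big]_{\delta h}\quad(1\le i\le n),\qquad b_0=\zeta_0^m[w]_{\delta h},$$
$$\varphi=\mu^2\Big(\sum_{i=1}^nb_i(x)f_{\theta_i}(y_i)+b_0(x)B(y)\Big),\qquad S=w+c_1b_0B.$$
By (2.3),
$$0\le b_i\le U_{ii}+w,\qquad U_{ii}-b_i\le-(1-8\delta)w\ \text{ where }b_0>0.\tag{3.2}$$

For $k\le3$ we have $|D^kb_i|\le P^Ch^{-k}w$. We also have $|D^kb_0|\,B\le P^Ch^{-k}S$, because
$$\zeta_0^{m-3}B=(\zeta_0^mB)^{1-3/m}B^{3/m}\le C(1+\zeta_0^mB).$$
Put
$$M_i=U_{ii}+b_if''_{\theta_i}(y_i)+b_0B_{ii}(y).$$
For $C_1$ large, it follows that
$$|D^k\varphi|\le P^C\mu^{2-k}S,\qquad|\tilde U_{ii}-M_i|\le P^C\frac\mu hS\le\delta^2S.\tag{3.3}$$

We claim that $\min_iM_i\le-(1-C\delta)S$. Suppose first that $b_0=0$ or $B\le Ce^{-2K}$. Choose $j$ with $U_{jj}=-w$. Then $b_j=0$, and $b_0(B+|B_{jj}|)\le C\delta w$ because $e^{-K}\le\delta^3$. This proves the claim in that case. Otherwise, the index $i$ from Lemma 3.1(i) satisfies $M_i\le-(1-8\delta)w-c_1b_0B$, by (3.2).

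Thus $\tilde w\ge(1-C\delta)S$. Together with (3.3), this proves (2.4). By (3.2),
$$-w+b_0B_{ii}\le M_i\le(U_{ii}+w)/\theta_i+b_0B_{ii}.$$
Parts (a) and (b) now follow from Lemma 3.1 and (2.1). In case (c), both $S$ and $b_0B$ are comparable to $e^Kw$, while $(U_{ii}+w)/\theta_i\le C\lambda w/\delta\le C\delta^2S$. So (c) follows from Lemma 3.1(ii). ∎

**Thick networks.** Take $\delta=\delta_0$ and all $\theta_i=1/10$. Apply the lemma with $n\lambda$ in place of $\lambda$, and with $K^2\le\lambda$. We obtain constants $T=T(n)\ge n$ and $\rho_*=\rho_*(n)\ge1$ such that
$$\tilde\rho\le T\lambda\quad\text{on }Z_h,\tag{3.4}$$
$$\tilde\rho(x)\le\rho_*\quad\text{if }y\notin\mathcal N\text{ and either }x\in Z\text{ or }\rho(x)\le0.\tag{3.5}$$
These two constants are fixed from now on.

## 4. Efficient blocks and the weak Harnack exponent

Let $M^{\lambda,j}$ be the vector whose $j$-th entry is $-1$ and whose other entries equal $\lambda$.

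**Definition.** A *block* with input $\lambda$, output $\lambda'$, mesh $L\in\mathbb N$, gain $g$ and waste $\eta$ is a function $0\le\psi\in C^\infty_c((0,1)^n)$ with the following data. Each of the $L^n$ closed grid cubes $Q\subset[0,1]^n$ of side $1/L$ has a weight $W_Q>0$ and is labelled good or bad. We require:

* **(B1)** $1+\sum_{k=0}^3|D^k\psi|\le LW_Q$ on every $Q$.
* **(B2)** On a good cube, $M^{\lambda,n}+\mathbf D\psi\le-W_Q\mathbf 1$ and $W_Q\ge e^g$.
* **(B3)** On a bad cube, $M^{\lambda,n}+\mathbf D\psi\le W_QM^{\lambda',j}$ for some $j=j(Q)$. The bad cubes have total volume at most $\eta$.

Let $\psi^{(j)}$ be $\psi$ with the variables $x_j$ and $x_n$ exchanged. If $\mathbf DU\le WM^{\lambda,j}$ on a cube $x_0+s[0,1]^n$, then *inserting* the block there means adding $Ws^2\psi^{(j)}((x-x_0)/s)$ to $U$.

Suppose we insert a block $\psi_2$ of mesh $L_2$ into some cubes of a block of mesh $L_1$. We multiply the weights in those cubes. We subdivide the other cubes, keeping their weights and labels. The result $\psi$ satisfies (B1) with mesh $L_1L_2$, since on a subcube $Q'$ of a cube $Q$ that received $\psi_2$,
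$$1+\sum_k|D^k\psi|\le L_1W_Q\Big(1+\sum_k|D^k\psi_2|\Big)\le L_1L_2W_QW_{Q'}.$$

**Lemma 4.1.** *Let $n\ge2$ and $\sigma=1/(10n)$. For $\lambda\ge C$ there is a block with input $\lambda$, output $\lambda^+:=\lambda^{1+\sigma}+C_2\lambda$, mesh at most $\lambda^C$, gain $\lambda^\sigma$ and waste*
$$(1+C\lambda^{-\sigma})(\lambda/\lambda^+)^{n-1}.$$
*Here $C_2$ depends only on $n$.*

*Proof.* Put $\theta=\lambda^{-\sigma}$. Apply Lemma 3.2, with $n\lambda$ in place of $\lambda$, to a quadratic polynomial with $\mathbf DU=M^{\lambda,n}$. Use the parameters
$$\theta_1=\dots=\theta_{n-1}=\theta,\quad\theta_n=\delta=h=\theta^n,\quad K=2/\theta,\quad Z=[\delta,1-\delta]^n,\quad y_0=0.$$
Let $\psi$ be the correction. We have $1+U_{nn}/w=0$ and $(K/\delta)^2\le4\lambda$. So (a) gives $\tilde U_{ii}\le(1+C\theta)(\lambda/\theta)\tilde w$ for all $i$.

Choose $L=\lceil\lambda^C\rceil$ so large that $1/L\le\delta\mu$ and that, on each subcube with centre $x_Q$, every $\tilde U_{ii}$ varies by at most $\delta\tilde w(x_Q)$. This is possible by tameness.

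Call $Q$ good if all the conditions in (c) hold throughout $Q$, and then put $W_Q=ce^K\ge e^{1/\theta}$. Otherwise put $W_Q=(1-\delta)\tilde w(x_Q)$. Then (B2) and the inequality in (B3) hold. For $L$ large, (B1) follows from (2.4) and (c).

At a point of a bad cube, one of the following holds: $x$ is within $2\delta$ of the boundary; some $\|y_i\|\le4\delta$; or $\|y_i\|\le\theta/2+3\delta$ for all $i<n$. The bad volume is therefore at most
$$C\delta+(1+\mu)^n(\theta+6\delta)^{n-1}\le(1+C\theta)\theta^{n-1}.\qquad∎$$

The factor $1+C\lambda^{-\sigma}$ allows us to iterate this lemma with bounded total loss.

**Proposition 4.2.** *Given $\Gamma,\lambda_*\ge1$, there is $A=A(n,\Gamma,\lambda_*)\ge1$ such that for every $\lambda\ge A$ there is a block with input $\lambda_*$, output $\lambda$, mesh $L$, gain $g$ and waste $Ag\lambda^{1-n}$, where*
$$\Gamma\log(L\lambda)\le g\le\lambda^{1/10}.$$

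*Proof.* Let $C_3$ be the exponent in the mesh bound of Lemma 4.1, and put $\Gamma'=(4C_3+1)\Gamma$. Fix $\bar\lambda\ge\lambda_*$ large in terms of $n$ and $\Gamma$. The map $\lambda\mapsto\lambda^+$ is continuous and increasing. Hence every $\lambda\ge\bar\lambda$ equals $\lambda_J$ for some sequence $\lambda_{k+1}=\lambda_k^+$ with $\lambda_0\in[\bar\lambda,\bar\lambda^+]$. Put $g_k=2^k\Gamma'\log\lambda_0$. For large $\bar\lambda$,
$$\log\lambda_k\le(3/2)^k\log\lambda_0,\qquad\lambda_{k+1}^\sigma\ge2\lambda_k^\sigma,\qquad2g_k\le\lambda_k^\sigma.$$

We construct blocks $\mathcal B_k$ with input $\lambda_0$, output $\lambda_k$, gain $g_k$, waste $\eta_k$ and mesh $L_k\le e^{g_k}$. The block $\mathcal B_0$ has $\psi=0$ and a single bad cube of weight $1$.

Given $\mathcal B_k$, insert the block of Lemma 4.1 with input $\lambda_k$ into every bad cube. By (B1), these cubes have weight at least $1/L_k\ge e^{-g_k}$. So the new good cubes have weight at least $e^{g_k}$. We obtain a block $\mathcal B_k'$ with output $\lambda_{k+1}$ and gain $g_k$.

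Next insert $\mathcal B'_k$ into each of its own good cubes. This is allowed because $-\mathbf 1\le M^{\lambda_0,n}$. The result $\mathcal B_{k+1}$ has gain $2g_k=g_{k+1}$, and
$$\log L_{k+1}\le2(\log L_k+C_3\log\lambda_k),\qquad\eta_{k+1}=2(1+C\lambda_k^{-\sigma})\Big(\frac{\lambda_k}{\lambda_{k+1}}\Big)^{n-1}\eta_k.$$
The first relation gives
$$\frac{\log L_k}{g_k}\le\sum_{i<k}\frac{C_3\log\lambda_i}{g_i}\le\frac{4C_3}{\Gamma'}.$$
This closes the induction and yields $\Gamma\log(L_k\lambda_k)\le g_k$. The second relation gives
$$\eta_J\le C2^J(\lambda_0/\lambda)^{n-1}\le Ag_J\lambda^{1-n}.$$
Finally, a block with input $\lambda_0$ is also a block with input $\lambda_*\le\lambda_0$. ∎

**Proof of Theorem 2.** The lower bound is (1.2). For the upper bound, take the block of Proposition 4.2 with $\Gamma=4$, $\lambda_*=1$ and $\lambda=\Lambda/n$. For large $\Lambda$, its waste $\eta=Ag\lambda^{1-n}$ is at most $1/2$.

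Start from $U_0=8-|x|^2/2$ on $B_4$. Insert the block into $[0,1/(2n)]^n$, and then repeatedly into all the good cubes. After $k$ generations we have a smooth function $U_k\ge0$ with $U_k(0)=8$. It is a supersolution by (B2), (B3) and (2.2).

The good cubes of generation $k$ have side $L^{-k}/(2n)$ and total volume at least $c(1-\eta)^k$. On each of them $\partial_{11}U_k\le-e^{kg}$. Since $U_k\ge0$, it follows that $U_k>ce^{kg}L^{-2k}\ge ce^{kg/2}$ on half of each such cube. Letting $k\to\infty$, every admissible exponent $q$ satisfies
$$qg/2\le-\log(1-\eta)\le2\eta.$$
Hence $q\le4A\lambda^{1-n}$. ∎

## 5. Lowering the ratio on a sparse set

In this section $0\le\chi\le1$ is smooth and periodic, with
$$|D^k\chi|\le C(n,k)L^k\quad(k\ge1),\qquad\int_{[0,1]^n}\chi\le\eta,\tag{5.1}$$
where $L\ge1$.

**Lemma 5.1.** *For $p\in[1/(4T),\infty)^n$ and $z\in[0,1]$, there are a unique periodic function $\xi=\xi(p,z;y)$ of mean zero and a unique constant $\kappa$ such that*
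$$\sum_i(p_i+z\chi)\xi_{ii}=\kappa-z\chi.\tag{5.2}$$
*The function $\xi$ is smooth in $(p,z,y)$ and vanishes for $z=0$. Its derivatives of order at most $3$ are bounded by $CL^C$. Moreover, $\kappa\le\eta$.*

*Proof.* All integrals are over the torus. We use the Miranda–Talenti identity $\int v_{ii}\Delta v=\sum_k\int v_{ik}^2$. If $\sum(p_i+z\chi)v_{ii}=F+\text{const}$, then multiplying by $\Delta v$ and integrating gives
$$\|D^2v\|_{L^2}\le4T\|F\|_{L^2}.$$
Uniqueness follows, and existence follows by the method of continuity from $z=0$. Elliptic regularity and the implicit function theorem give smoothness.

Differentiate (5.2) in $(p,z,y)$ and apply the estimate inductively. For each derivative $\partial^\beta$, this gives $\|D_y^2\partial^\beta\xi\|_{L^2}\le C(n,\beta)L^{|\beta|}$. The Poincaré and Sobolev inequalities then give the pointwise bounds.

Finally, put $b=z\chi$ and $v=1+\Delta\xi$, so that $\sum p_i\xi_{ii}+bv=\kappa$. Integrating gives $\kappa=\int bv$. Multiplying by $v$ and integrating gives $\kappa\ge\int bv^2$. By the Cauchy–Schwarz inequality, $\kappa^2\le\kappa\int b$. Hence $\kappa\le\eta$. ∎

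**Lemma 5.2.** *Let $\lambda\ge C$ and $\lambda^{-n}\le\eta\le1/(64T^2)$. Let $Z$ be compact, and let $U$ be $h$-tame on $Z_h$ with $\rho\le2T\lambda$ there. Put $P=L\lambda$ and $\mu=hP^{-C_4}$, with $C_4=C_4(n)$ large. There is an $(h,P^C)$-correction $\varphi$ of $U$ in $Z_h$ such that:*

(a) *$\varphi=0$ near every point where $\rho\le\lambda/2$;*

(b) *$\tilde\rho\le\rho+32T^2\eta\lambda$ on $Z_h$;*

(c) *$\tilde\rho(x)\le2\lambda$ if $x\in Z_{h/2}$ and $\chi(x/\mu)=1$.*

*Proof.* Put $r=h\lambda^{-n-2}$ and $Y=\overline{Z_{h/2}}\cap\{\rho\ge\lambda\}$. By (2.3), $\rho\ge3\lambda/4$ on $Y_{2r}$. Choose $z\in C_c^\infty(Y_r;[0,1])$ with $z=1$ on $Y$ and $|D^kz|\le Cr^{-k}$.

Let $j(x)$ be the least index with $U_{jj}=-w$. On $Y_r$ define
$$s=[\lambda/\rho-3\eta]_r,\qquad\pi=[e_{j(\cdot)}]_r,\qquad p=s\mathbf 1+\lambda\pi,\qquad t=[\Delta U]_r.$$
Then $\pi$ is a probability vector, $1/(4T)\le s\le2$, $s\ge\lambda/\rho-4\eta$ and $t\ge w$. Before mollification we have the identity
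$$\big((\lambda/\rho-3\eta)\mathbf 1+\lambda e_j\big)\cdot\mathbf DU=-3\eta\Delta U.$$
Therefore (2.3) gives
$$p\cdot\mathbf DU=-3\eta t+O(\lambda^{-n-1}w),\qquad\Delta U=t+O(\lambda^{-n-2}w).$$

By Lemma 5.1, $|\xi|\le P^{C_5}z$ for some $C_5=C_5(n)$. Define
$$\varphi(x)=\mu^2t(x)\Big(\xi\big(p(x),z(x);x/\mu\big)+P^{C_5}z(x)\Big)\ge0.$$
This function is supported in $\operatorname{supp}z$, so (a) holds. For $k\le3$,
$$|D^k\varphi|\le P^C\mu^{2-k}w,\qquad\mathbf D\varphi=t\,\mathbf D_y\xi+O(P^Cw\mu/h),$$
with $C$ independent of $C_4$. For $C_4$ large, (5.2) yields on $Y_r$
$$(p+z\chi\mathbf 1)\cdot\mathbf D\tilde U=(\kappa-3\eta)t+O(\lambda^{-n-1}w)\le-\eta w.$$
Since $\mathbf D\tilde U\ge-\tilde w\mathbf 1$, we conclude that
$$\tilde w\ge\frac{\eta w}{\lambda+3n},\qquad\tilde\rho\le\frac\lambda{s+z\chi}.$$
The first inequality gives (2.4). The second gives
$$\tilde\rho\le\frac{\rho}{1-4\eta\rho/\lambda}\le\rho+\frac{8\eta\rho^2}\lambda,$$
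which proves (b). For (c), use $z\chi=1$ if $\rho(x)\ge\lambda$, and use (b) otherwise. ∎

## 6. One round for two supersolutions

Now let $n\ge3$. Put $\lambda_*=4(2\rho_*+n)$, and let $\Gamma\ge2$, to be fixed below. For large $\lambda$, take the block of Proposition 4.2, with mesh $L$ and gain $g$.

Let $E^0$ be the union of the bad cubes of $\psi^{(1)},\dots,\psi^{(n)}$, extended periodically. Let $\chi$ be the mollification, at scale $1/L$, of the indicator function of $(E^0)_{2/L}$. Then $\chi=1$ on $(E^0)_{1/L}$, and (5.1) holds with
$$\eta=n7^nAg\lambda^{1-n}.\tag{6.1}$$
For large $\lambda$, we have $\lambda^{-n}\le\eta\le1/(64T^2)$. Put $P=L\lambda$.

**Proposition 6.1.** *There is $C_0=C_0(n)\ge1$, independent of $\Gamma$, such that the following holds for $\lambda$ large in terms of $n$ and $\Gamma$. Let $Z$ be compact. Let $U^1,U^2$ be $h$-tame on $Z_h$ with $\rho^1,\rho^2\le2T\lambda$ there, and suppose that $\min(\rho^1,\rho^2)\le\rho_*$ on $Z$. Then $U^1,U^2$ have $(h,P^{C_0})$-corrections in $Z_h$ such that:*

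(i) *$\tilde\rho^\nu\le\max(\rho^\nu,T\lambda)+32T^2\eta\lambda$ for $\nu=1,2$;*

(ii) *$\min(\tilde\rho^1,\tilde\rho^2)\le\rho_*$ on $Z$, and also at every point where $\rho^1,\rho^2\le0$;*

(iii) *$\tilde w^1\tilde w^2\ge e^gP^{-2C_0}w^1w^2$ on $Z$.*

*Proof.* **Step 1: make room.** Apply Lemma 5.2 to both functions, with the same period $\mu$.

**Step 2: insert blocks.** Let $\mathcal G$ be the family of closed cubes of the grid $\mu\mathbb Z^n$ that meet $Z_{h/4}$. Let $X^\nu$ be the union of those cubes of $\mathcal G$ on which the original ratio satisfies $\rho^\nu\le2\rho_*$. Step 1 did not change $U^\nu$ on $X^\nu$.

On such a cube, let $W$ be half the value of $w^\nu$ at the centre. By (2.1) and (2.3), we have $\mathbf DU^\nu\le WM^{\lambda_*,j}$ on the cube, for some $j$. Insert the block there.

Call the resulting functions $\hat U^\nu$. By (B1), Steps 1 and 2 together form an $(h,P^C)$-correction. Hence both $\hat U^\nu$ are $r$-tame for some $r=hP^{-C}\le\mu/(2L)$.

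Put $E=\mu E^0\cap\bigcup\mathcal G$. By (B2),
$$\hat\rho^\nu\le0,\qquad\hat w^\nu\ge\tfrac14e^gw^\nu\qquad\text{on }X^\nu\setminus E.\tag{6.2}$$
We also have
$$\hat\rho^\nu\le n\lambda\qquad\text{on }X^\nu\cup E_{2r}.\tag{6.3}$$
On $X^\nu$, this follows from (B2) and (B3). On $E_{2r}\setminus X^\nu$, it follows from Lemma 5.2(c), since $E_{2r}\subset Z_{h/2}$ and $\chi(x/\mu)=1$ on $E_{2r}$.

**Step 3: insert two disjoint networks.** Put
$$Z^\nu=E\cup\overline{E_r\setminus X^\nu},$$
so that $(Z^\nu)_r\subset E_{2r}$. Apply the thick version of Lemma 3.2 to $\hat U^\nu$, with the set $Z^\nu$, the scale $r$ and $K=g$. This is permitted by (6.3) and by $2\log\lambda\le g\le\lambda^{1/10}$.

Use $y_0=0$ for $\nu=1$ and $y_0=\frac12\mathbf 1$ for $\nu=2$. The two networks have the same period. **They are disjoint.** Indeed, since $2(n-1)>n$, a common point would have a rescaled coordinate at distance less than $1/4$ from both $\mathbb Z$ and $\mathbb Z+\frac12$.

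Call the results $\tilde U^\nu$. The three steps together form an $(h,P^C)$-correction, with $C$ depending only on $n$. Property (i) follows from Lemma 5.2(b), (6.3) and (3.4).

We claim that for each $x\in Z$ there is a $\nu$ with
$$\tilde\rho^\nu(x)\le\rho_*,\qquad\tilde w^\nu(x)\ge e^gP^{-C}w^\nu(x).\tag{6.4}$$

* Suppose $x\in E_r$. Choose $\nu$ whose network misses $x$. If $x\in Z^\nu$, then (6.4) follows from (3.5) and Lemma 3.2(c). Otherwise $x\in X^\nu\setminus E$, and (6.4) follows from (6.2), (3.5) and Lemma 3.2(a).
* Suppose $x\notin E_r$. Choose $\nu$ with $\rho^\nu(x)\le\rho_*$. By (2.3), $B_r(x)\subset X^\nu$. Hence $\operatorname{dist}(x,Z^\nu)\ge r$, and Step 3 does not change $\hat U^\nu$ near $x$. So (6.4) follows from (6.2).

By (2.4), the quantity $w$ of the other function decreases by at most a factor $P^C$. This proves (iii), and it proves (ii) on $Z$.

Finally, suppose that $\rho^1(x),\rho^2(x)\le0$. Step 1 changes nothing near $x$. So either $x\in E\subset Z^1\cap Z^2$, or $\hat\rho^1(x),\hat\rho^2(x)\le0$. In both cases (3.5) applies to a function whose network misses $x$. ∎

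## 7. Proof of Theorem 1

Fix $\Gamma=100C_0$, so that $A$ depends only on $n$. For large $\Lambda$, put
$$\lambda=\frac\Lambda{3T},\qquad\ell=e^{g/100},\qquad N=\Big\lfloor\frac1{64T\eta}\Big\rfloor,\qquad R=\ell^{2N},\qquad\alpha=\ell^{-10N}.$$
Then $\ell\ge P^{C_0}\ge\lambda$ and $N\ge3$. By (6.1),
$$\log(1/\alpha)=gN/10\ge c\Lambda^{n-1}.\tag{7.1}$$

### 7.1 The iteration

Start from $U^1=U^2=-\log|x|$ on $\mathbb R^n\setminus\{0\}$. For this function $U_{ii}=(2x_i^2-|x|^2)/|x|^4$. Since $n\ge3$, it has $w\ge1/(3|x|^2)$ and $\rho<0$. It is $c|x|$-tame at $x$.

In round $k=0,1,2,\dots$, apply Proposition 6.1 with
$$Z^{(k)}=\{\ell^{-k}\le|x|\le\ell^{N-k}\},\qquad h_k=\ell^{-k-1}.$$
This adds $(h_k,\ell)$-corrections in a subset of $\{\frac12\ell^{-k}<|x|<2\ell^{N-k}\}$. Each point is therefore affected by at most $N+1$ rounds. The hypotheses of the proposition hold by induction:

* Before round $k$, both functions are $h_k$-tame on $\{|x|\ge\frac12\ell^{-k}\}$. Indeed, a round reduces the scale of tameness by at most a factor $\ell$, and the functions still equal $-\log|x|$ in the newly added inner annulus.
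* By (i), we always have $\rho^\nu\le T\lambda+32(N+1)T^2\eta\lambda\le2T\lambda$.
* Before round $k$, both functions equal $-\log|x|$ for $|x|<\ell^{-k}$. So (ii) shows that, after round $k$, $\min(\rho^1,\rho^2)\le\rho_*$ on $\{0<|x|\le\ell^{N-k}\}$. This set contains $Z^{(k+1)}$.

We obtain smooth functions $U^\nu=-\log|x|+V^\nu$ on $\mathbb R^n\setminus\{0\}$, with $V^\nu\ge0$, $w^\nu>0$ and $\rho^\nu\le2\Lambda/3$. By (2.2) and a partition of unity, there are smooth maps $a^\nu:\mathbb R^n\setminus\{0\}\to[1,\Lambda]^n$ with
$$a^\nu\cdot\mathbf DU^\nu\le-w^\nu.\tag{7.2}$$

Let $0<|x|\le1$. The rounds affecting $x$ have $|x|\ell^{-N-2}\le h_k\le|x|$. Applying (2.4) at most $N+1$ times gives
$$1+V^\nu+|x||\nabla V^\nu|\le R|x|^2w^\nu,\qquad U^\nu\text{ is }(|x|/R)\text{-tame at }x.\tag{7.3}$$
Moreover, $x\in Z^{(k)}$ for at least $N$ values of $k$. By (iii), each of these rounds multiplies $w^1w^2$ by at least $\ell^{98}$. At most one other round affects $x$, and it loses at most a factor $\ell^2$. Hence
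$$|x|^2\max(w^1,w^2)\ge\ell^{45N}.\tag{7.4}$$

### 7.2 The size of the two functions

We claim that
$$V^1+V^2>2/\alpha\quad\text{for }0<|x|\le\tfrac12,\tag{7.5}$$
$$\min_{|x|=r}V^\nu\le R\quad\text{for }0<r\le\tfrac12,\ \nu=1,2.\tag{7.6}$$

For (7.5), choose $\nu$ attaining the maximum in (7.4), and let $s=|x|/(4R)$. By tameness, $w^\nu\ge w^\nu(x)/2$ on $B_s(x)$. By (7.2), the minimum principle applies on this ball to
$$U^\nu+\frac{w^\nu(x)}{4n\Lambda}|\cdot-x|^2.$$
Since $U^\nu\ge-\log|x|-1$ on $\partial B_s(x)$, we obtain
$$V^\nu(x)\ge\frac{w^\nu(x)s^2}{4n\Lambda}-1\ge\frac{\ell^{41N}}{64n\Lambda}-1>\frac2\alpha.$$

For (7.6), let $k$ be the largest integer with $2\ell^{N-k}>r$. Let $U$ be the $\nu$-th function after round $k$. It equals $U^\nu$ on $\partial B_r$. It equals $-\log|x|$ for $|x|\le r':=\ell^{-k}/2$, and $r/(4\ell^N)<r'<r$. Since its $w$ is positive, $U$ has no local minimum. Therefore $\min_{\partial B_r}U\le-\log r'$, and so
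$$\min_{\partial B_r}V^\nu\le\log(4\ell^N)\le R.$$

### 7.3 Barriers and the solution

Let $\Omega=B_{1/2}$. On $\overline\Omega\setminus\{0\}$ define
$$\overline u=|x|^\alpha(\alpha V^1-1),\qquad\underline u=|x|^\alpha(1-\alpha V^2).$$
By (7.5), $\underline u<\overline u$. Differentiating and using (7.3), we find
$$\frac{\overline u_{ii}}{\alpha|x|^\alpha}=V^1_{ii}+\frac{2\alpha x_iV^1_i}{|x|^2}+(\alpha V^1-1)\Big(\partial_{ii}\log|x|+\frac{\alpha x_i^2}{|x|^4}\Big)=U^1_{ii}+O(\alpha Rw^1).$$
Since $\Lambda\alpha R$ is small, (7.2) gives $a^1\cdot\mathbf D\overline u<0$. In the same way, $a^2\cdot\mathbf D\underline u>0$.

For $\tau>0$, put $\overline u_\tau=\overline u+\tau U^1$ and $\underline u_\tau=\underline u-\tau U^2$. These satisfy the same strict differential inequalities, and they tend to $+\infty$ and $-\infty$, respectively, at the origin. Thus
$$\{(x,z):z\ge\overline u_\tau(x)\}\quad\text{and}\quad\{(x,z):z\le\underline u_\tau(x)\}$$
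are disjoint closed subsets of $\overline\Omega\times\mathbb R$ that avoid $\{x=0\}$. Choose a smooth map $a:\overline\Omega\times\mathbb R\to[1,\Lambda]^n$ equal to $a^1(x)$ on the first set and to $a^2(x)$ on the second. Consider the problem
$$\sum_ia_i(x,u_\tau)\,\partial_{ii}u_\tau=0\ \text{ in }\Omega,\qquad u_\tau=\underline u\ \text{ on }\partial\Omega.\tag{7.7}$$

For $v\in C(\overline\Omega)$, the linear problem with coefficients $a(x,v(x))$ has a unique strong solution. This solution depends continuously on $v$ and satisfies a global Hölder bound independent of $v$ and $\tau$ [GT, Corollaries 9.18 and 9.29]. Schauder's fixed point theorem therefore solves (7.7). The solution is smooth in $\Omega$ by interior regularity.

At a positive maximum of $u_\tau-\overline u_\tau$ we would have $a=a^1$, and hence $a^1\cdot\mathbf D(u_\tau-\overline u_\tau)>0$. This is impossible. The same argument applies from below, so $\underline u_\tau\le u_\tau\le\overline u_\tau$.

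Along a sequence $\tau\to0$, the $u_\tau$ converge uniformly to a function $u$. By stability, $u$ solves (1.1) in all of $\Omega$, and $\underline u\le u\le\overline u$ away from the origin. By (7.6) and $\alpha R\le1/2$,
$$\min_{\partial B_r}u\le-\tfrac12r^\alpha,\qquad\max_{\partial B_r}u\ge\tfrac12r^\alpha\qquad(0<r\le\tfrac12).$$
In view of (7.1), the function $2u(x/2)$ is the required example. The lower bound for $\alpha(n,\Lambda)$ is Mooney's.

### 7.4 The Harnack constant

Harnack's inequality implies $\operatorname{osc}_{B_{r/2}}u\le(1-1/H)\operatorname{osc}_{B_r}u$. Iterating this for our example gives $1-1/H\ge2^{-\alpha}\ge1-\alpha$. Hence $H\ge1/\alpha\ge\exp(c\Lambda^{n-1})$.

For the upper bound we track constants in the standard argument. Let $u>0$ solve (1.1) in $B_4$, with $u(0)=1$. Put $b=n/\varepsilon_M$ and $d(x)=\frac12-|x|$. Let $x_0$ maximize $d^bu$ on $\overline B_{1/2}$, and put $r=d(x_0)/(100b)$. Then $u\le\frac32u(x_0)$ on $B_r(x_0)$.

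The Alexandrov–Bakelman–Pucci estimate, applied to $u-u(x_0)(\frac12+|x-x_0|^2/r^2)$, gives
$$|\{u\ge u(x_0)/2\}\cap B_r(x_0)|\ge c(r/\Lambda)^n.$$
By (1.2) and $\Lambda\varepsilon_M\le1$, this measure is at most $Cu(x_0)^{-\varepsilon_M}$. Thus $d(x_0)^bu(x_0)\le(C\Lambda b)^b$, and so $\sup_{B_{1/4}}u\le\exp(C\Lambda^{n-1}\log\Lambda)$. A chain of $C$ balls completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 3

By [NT2, Theorem 1.3], it suffices to show that $\varepsilon_{\rm Hess}\le p_r$ for each $r$. Fix $r$ and $q\in(p_r,1)$, and put $k=n-r$. We construct uniformly bounded smooth supersolutions for which $\int_{B_{1/2}}\underline\Theta^{\,q}$ is unbounded.

**An eigenvector.** For $\beta>0$, $0\le j\le k$ and $0\le p<1$, put
$$P_j(z)=(1+\beta z)^j(1-z)^{n-j},\qquad J_j(p)=-\int_0^1z^{-p}P_j'(z)\,dz.$$
Then $J_j(0)=1$ and $J_0>0$.

For $\beta=\Lambda r/k$, the function $P_k'$ changes sign exactly once in $(0,1)$, from positive to negative, at some point $z_0$. Hence $z_0^pJ_k(p)$ is strictly decreasing in $p$. By (1.3), $J_k(q)<0$. Decrease $\beta$ slightly, so that
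$$k\beta<\Lambda r,\qquad J_k(q)<0.$$
Let $p\in(0,q)$ be the first point at which one of $J_1,\dots,J_k$ vanishes, and let $k'\le k$ be the least index with $J_{k'}(p)=0$. Writing $J_j=J_j(p)$, we have $J_0,\dots,J_{k'-1}>0$.

Consider the generator of the Ehrenfest urn,
$$(\mathcal Af)_j=\frac{n-j}{1+\beta}(f_{j+1}-f_j)+\frac{j\beta}{1+\beta}(f_{j-1}-f_j).$$
A direct computation gives $(\mathcal AP)_j=-zP_j'$. For $j<k'$ we have $j\le n-2$, so $P_j'(1)=0$. Integration by parts yields
$$(\mathcal AJ)_j=\int_0^1z^{-p}(zP_j')'\,dz=-pJ_j\qquad(j<k').\tag{8.1}$$

**Splitting a Hessian.** Suppose that $u$ is smooth and $D^2u=\operatorname{diag}v$ on a cube. Let $v=tv^++(1-t)v^-$ with $0<t<1$, where $v^+\ge v^-$ differ only in the $i$-th entry and $M^-_\Lambda(\operatorname{diag}v^+)<0$.

Take a smooth periodic $f$ such that $f''$ is a fine mollification of the step function equal to $v_i^+-v_i$ on a fraction $t$ of the period and to $v_i^--v_i$ on the rest. Add $\mu^2\zeta(x)f(x_i/\mu)$ to $u$, where $0\le\zeta\le1$ is a cutoff supported in the cube and equal to $1$ on most of it.

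The new Hessian is within $O(\mu)$ of the segment between $\operatorname{diag}v^-$ and $\operatorname{diag}v^+$. For small $\mu$, the new function is therefore a supersolution on the cube, and it is as close to $u$ in $L^\infty$ as we wish. Its Hessian equals $\operatorname{diag}v^+$ and $\operatorname{diag}v^-$ on finite unions of subcubes whose volume fractions are arbitrarily close to $t$ and $1-t$.

**The construction.** Take $\tau>0$ small, with $(1+\tau)k\beta<\Lambda r$. At stage $m$ we have a smooth supersolution $u_m$ in $B_1$ and a finite family of *active* cubes with disjoint interiors. On an active cube $Q$, the Hessian is diagonal with entries in $\{-a,\beta a\}$, where $a=(1+\tau)^m$, and the number $j(Q)$ of positive entries is less than $k'$. We start from $u_0=-|x|^2/2$ and one cube in $B_{1/2}$.

To pass to stage $m+1$, split the entries $1,\dots,n$ in turn into the two values $-(1+\tau)a$ and $(1+\tau)\beta a$. Stop modifying a subcube as soon as it has $k'$ positive entries. The subcubes that survive all $n$ splittings are the new active cubes.

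Every vector that occurs has at most $k$ positive entries, each at most $(1+\tau)\beta a$. Its other entries are at most $-a$. So $M^-_\Lambda$ is negative on it, and all the splittings are allowed. We keep $\|u_m\|_\infty\le1$, and we discard a volume fraction of at most $\tau^2$ in each splitting.

A negative entry changes sign on a volume fraction $\tau/(1+\beta)+O(\tau^2)$. A positive entry changes sign on a fraction $\beta\tau/(1+\beta)+O(\tau^2)$. Two or more entries change sign on a fraction $O(\tau^2)$. By (8.1) and $J_{k'}=0$, each stage multiplies
$$\sum_{Q\text{ active}}|Q|\,J_{j(Q)}$$
by at least $1-p\tau-C'\tau^2$, where $C'$ is independent of $m$ and $\tau$.

On the active cubes of stage $m$, the Hessian has the eigenvalue $-(1+\tau)^m$, so $\underline\Theta_{u_m}\ge(1+\tau)^m$. Therefore, for some $c'>0$ independent of $m$,
$$\int_{B_{1/2}}\underline\Theta_{u_m}^{\,q}\ge c'\big[(1+\tau)^q(1-p\tau-C'\tau^2)\big]^m.$$
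Since $q>p$, the right side tends to infinity when $\tau$ is small. Hence $\varepsilon_{\rm Hess}\le p_r$.

**Asymptotics.** With $\beta=\Lambda r/k$, integration by parts turns (1.3) into
$$\frac1p=\int_0^1z^{-p-1}(P_k(z)-1)\,dz.$$
As $\Lambda\to\infty$, uniformly for $0\le p\le1/2$, the right side equals
$$\beta^k\Big(\int_0^1z^{k-1-p}(1-z)^r\,dz+o(1)\Big).$$
Hence $p_r\sim k\binom nk\beta^{-k}$. For large $\Lambda$ the minimum occurs at $r=1$, and $p_1\sim n(n-1)^n\Lambda^{1-n}$. ∎
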